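# Genus characters and the failure of the Bourgain–Kontorovich conjectures on traces and denominators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain and Kontorovich conjectured that a finite continued fraction alphabet of dimension greater than 1/2 produces every sufficiently large admissible integer, both as a denominator and as a trace. We disprove both conjectures. The trace conjecture fails for every such alphabet contained in an odd residue class modulo 8, for example {1, 9, …, 97}. The obstruction comes from a genus character of a non-maximal quadratic order and depends on the primes dividing the conductor. For this example we also prove that congruences and this character exclude no other large admissible trace.

## 1. Introduction

For a word $w=(x_1,\dots,x_n)$ of positive integers, put

$$m(x)=\begin{pmatrix}x&1\\1&0\end{pmatrix},\qquad M_w=m(x_1)\cdots m(x_n)=\begin{pmatrix}a&b\\c&d\end{pmatrix}.$$

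Then $[0;x_1,\dots,x_n]=c/a$. An *alphabet* is a finite set $\mathcal A$ of positive integers. We use the following notation.

- $\delta_{\mathcal A}$ is the Hausdorff dimension of the set of infinite continued fractions with partial quotients in $\mathcal A$.
- $\mathcal D_{\mathcal A}$ is the set of denominators $a$ of words over $\mathcal A$.
- $\Gamma_{\mathcal A}\subset \mathrm{SL}_2(\mathbb Z)$ is the semigroup of matrices of even-length words over $\mathcal A$.
- $\mathcal T_{\mathcal A}$ is the set of traces of $\Gamma_{\mathcal A}$.

An integer is an *admissible denominator* if, for every $q\ge1$, it is congruent modulo $q$ to an element of $\mathcal D_{\mathcal A}$. *Admissible traces* are defined likewise.

**Conjecture D** [BK14, Conjecture 1.7]. If $\delta_{\mathcal A}>1/2$, then $\mathcal D_{\mathcal A}$ contains every sufficiently large admissible denominator.

**Conjecture T** [BK18, Conjecture 1.11]. If $\delta_{\mathcal A}>1/2$, then $\mathcal T_{\mathcal A}$ contains every sufficiently large admissible trace.

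Conjecture D is the corrected form of Hensley's refinement of Zaremba's conjecture. Conjecture T, together with a multiplicity bound, was proposed as a route to McMullen's Arithmetic Chaos Conjecture.

### Previous results

Bourgain and Kontorovich [BK14] proved that almost every admissible denominator occurs when $\delta_{\mathcal A}>307/312$. Huang [Hu] obtained density one for $\{1,\dots,5\}$. Preprints of Shkredov [Sh] and Zhang [Zh] announce Zaremba's conjecture, which concerns $\{1,\dots,A\}$ with $A$ large. For traces, [BK18] gives exponent of distribution $1/3-\varepsilon$ when $\delta_{\mathcal A}$ is close to 1. Kontorovich and Zhang [KZ] prove a density-one theorem for traces of Zariski-dense subgroups containing parabolic elements.

In the negative direction, reciprocity obstructions were discovered for Apollonian packings in [HKRS]. The closest result to ours is due to Rickards and Stange [RS]. They disproved a general version of the local–global conjecture, in which one applies an arbitrary linear functional to an orbit $\Gamma_{\mathcal A}v\subset\mathbb Z^2$. They showed that $[0;x_1,\dots,x_n,1,1,2]$ with $x_i\in\{4,8,\dots,128\}$ never has a square denominator.

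That example decides neither statement above. Its fixed tail lies outside the alphabet, so it does not describe $\mathcal D_{\mathcal A}$. The trace is not a linear functional of any orbit in $\mathbb Z^2$.

### New results

Define

$$\mathcal E=\{s^2-2:\ s>1,\ \text{every prime factor of } s \text{ is}\equiv1 \bmod 4\}=\{23,167,287,623,839,\dots\}.$$

**Theorem 1.** Let $\mathcal A$ have at least two letters and lie in one odd residue class modulo 8. Then $\mathcal E\cap\mathcal T_{\mathcal A}=\varnothing$, but infinitely many elements of $\mathcal E$ are admissible traces. If two letters differ by 8, all elements of $\mathcal E$ are admissible.

The alphabet $\{1,9,17,\dots,97\}$ has dimension greater than $1/2$. Hence **Conjecture T is false**.

The condition on the primes of $s$ cannot be dropped: $3^2-2$ and $7^2-2$ are the traces of $m(1)^4$ and $m(1)^8$.

**Theorem 2.** Let $\mathcal A$ lie in one residue class modulo 24 that is coprime to 24, and let two of its letters differ by 24. Then every $16s^2$ with $3\nmid s$ is an admissible denominator, and none lies in $\mathcal D_{\mathcal A}$.

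The alphabet $\{1,25,49,\dots,79993\}$ has dimension greater than $1/2$. Hence **Conjecture D is false**.

This last alphabet violates both conjectures. A second family gives more missing traces than $\mathcal E$ does.

**Theorem 3.** Let $\mathcal A\subset 10+68\mathbb Z$ have two letters that differ by 68. For every $s\equiv1232\pmod{2312}$, the integer $s^2+2$ is an admissible trace that is not in $\mathcal T_{\mathcal A}$. In particular, there are alphabets with $\delta_{\mathcal A}>1/2$ that miss $\gg\sqrt X$ admissible traces up to $X$.

The proofs use the following sign. For a matrix $M$ with nonnegative coprime bottom row $(c,d)$, put

$$J(M)=\begin{cases}\left(\frac dc\right)&c\text{ odd},\\[2pt] \left(\frac cd\right)&c\text{ even}.\end{cases}$$

These are Jacobi symbols, with $\left(\frac{\cdot}{1}\right)=1$.

Call a matrix $M\in\mathrm{SL}_2(\mathbb Z)$ with positive entries *compatible with $\mathcal A$* if, for every $q$, some $M'\in\Gamma_{\mathcal A}$ has $M'\equiv M \pmod q$ and $J(M')=J(M)$. Thus no test built from congruences and $J$ separates a compatible matrix from $\Gamma_{\mathcal A}$. Our last theorem shows that $\mathcal E$ is the complete obstruction of this kind.

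**Theorem 4.** Let $\{1,9\}\subset\mathcal A\subset1+8\mathbb Z$. A sufficiently large admissible trace $t$ is the trace of a compatible matrix if and only if $t\notin\mathcal E$.

These results do not affect alphabets containing $\{1,2\}$, density-one statements, or the Arithmetic Chaos Conjecture itself.

### Method

We use the idea behind the class number formulas of Kim and Mizuno [KiM], which follow Kaneko–Mizuno [KaM] and Zagier. They evaluate a genus character $L$-function of a non-maximal order in two ways: along continued fractions, and prime by prime, with separate factors at the conductor. We make the same two evaluations of the character on a single matrix.

A matrix $M\in\mathrm{SL}_2(\mathbb Z)$ of trace $t$ gives the form $[c,d-a,-b]$ of discriminant $(t+2)(t-2)$. Suppose $t\equiv3\pmod 4$ and $c>0$ is prime to this discriminant. Then $J(M)$ is the value on this form of the genus character attached to that factorization.

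If $t+2=s^2$, the character is trivial. Only the primes of $s$, which divide the conductor, can then make $J(M)$ negative. On the other hand, the continued fraction can force $J(M)=-1$. Theorem 4 comes from factoring the corresponding $L$-function.

## 2. The sign along a continued fraction

Let $N=2^eN_0>0$ with $N_0$ odd. Let $d,d'$ be positive, odd, prime to $N$, and congruent modulo $N_0$. Quadratic reciprocity gives

$$\left(\frac Nd\right)\left(\frac N{d'}\right)=\left(\frac 2{dd'}\right)^{e}(-1)^{\frac{N_0-1}{2}\cdot\frac{d'-d}{2}}.\tag{1}$$

In particular,

$$\left(\frac Nd\right)=\left(\frac N{d'}\right)\quad\text{if }4\mid N\text{ and }d\equiv d' \pmod N.\tag{2}$$

The next lemma is a form of the classical computation of Jacobi symbols by the Euclidean algorithm; compare [Gi] and [RS].

**Lemma 5.** Append a letter $x$ to a possibly empty word. The bottom row $(c,d)$ becomes $(c',c)$, where $c'=xc+d$, and $J$ is multiplied by

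$$\begin{cases}
1& c\text{ odd},\ c'\text{ even},\\
(-1)^{(c-1)(c'-1)/4}& c,c'\text{ odd},\\
1& c\equiv0\pmod 4,\\
\left(\frac{2}{dc'}\right)& c\equiv 2\pmod 8.
\end{cases}$$

*Proof.* In the first case the new sign is $\left(\frac{c'}c\right)=\left(\frac dc\right)$. In the second it is $\left(\frac c{c'}\right)$, and reciprocity applies.

If $c$ is even, the old and new signs are $\left(\frac cd\right)$ and $\left(\frac c{c'}\right)$. Both equal 1 when $c=0$. Otherwise use (2) in the third case. In the fourth, use (1) with $e=1$ and $N_0\equiv1\pmod 4$. ∎

The case $c\equiv6\pmod 8$ will not be needed.

**Proposition 6.** Let $r$ be odd, and let $w$ be a word of length $n$ whose letters are all $\equiv r\pmod 8$. Then $M_w \bmod 8$ and $J(M_w)$ depend only on $r$ and $n \bmod 12$, as follows.

| $n \bmod 12$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 |
|---|---|---|---|---|---|---|---|---|---|---|---|---|
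| $c \bmod 8$ | 0 | 1 | $r$ | 2 | $3r$ | 5 | 0 | 5 | $5r$ | 2 | $7r$ | 1 |
| $d \bmod 8$ | 1 | 0 | 1 | $r$ | 2 | $3r$ | 5 | 0 | 5 | $5r$ | 2 | $7r$ |
| $J$ | + | + | + | + | − | − | − | − | − | − | + | + |

For $n\equiv0,2,4,6,8,10$, the trace is respectively $\equiv2,3,7,2,7,3\pmod 8$.

*Proof.* Put $f_{-1}=1$, $f_0=0$ and $f_{n+1}=rf_n+f_{n-1}$. Then

$$M_w\equiv m(r)^n=\begin{pmatrix}f_{n+1}&f_n\\f_n&f_{n-1}\end{pmatrix}\pmod 8.$$

Using $r^2\equiv1\pmod 8$ gives the first two rows, the traces, and $m(r)^{12}\equiv I$.

Whenever two consecutive values of $c$ are odd, one of them is $\equiv1\pmod4$. By Lemma 5, the sign can therefore change only at the steps $3\to4$ and $9\to10$. At these steps $dc'\equiv3r^2$ and $dc'\equiv35r^2$ respectively. Both are $\equiv3\pmod 8$, so the sign changes at both. ∎

## 3. The sign prime by prime

**Proposition 7.** Let $\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\mathrm{SL}_2(\mathbb Z)$ have trace $t$, and let $p$ be an odd prime dividing $c$. For either choice of sign,

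$$\left(\frac dp\right)=\begin{cases}\left(\frac{t\pm2}{p}\right)&p\nmid t\pm2,\\[3pt] \left(\frac{\mp1}{p}\right)&p\mid t\pm2.\end{cases}$$

In particular, $\left(\frac dp\right)=1$ for every odd prime $p\mid c$ if $t\in\mathcal E$, or if $t-2$ is a square.

*Proof.* Since $ad-bc=1$, we have

$$d(t\pm2)=(d\pm1)^2+bc.\tag{3}$$

Also $p\nmid d$. If $p\nmid t\pm2$, then $d(t\pm2)$ is a nonzero square modulo $p$. If $p\mid t\pm2$, then $d\equiv\mp1\pmod p$. ∎

No primitivity of the form $[c,d-a,-b]$ is assumed. This matters because we must exclude every matrix of trace $t$ in $\Gamma_{\mathcal A}$.

## 4. Admissibility and dimension

Put $L=\begin{pmatrix}1&1\\0&1\end{pmatrix}$ and $R=\begin{pmatrix}1&0\\1&1\end{pmatrix}$. Suppose $x,x+g\in\mathcal A$ with $g>0$.

The image $H_q$ of $\Gamma_{\mathcal A}$ in $\mathrm{SL}_2(\mathbb Z/q)$ is a nonempty subsemigroup of a finite group, so it is a group. We have

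$$m(x+g)m(x)=L^gm(x)^2,\qquad m(x)m(x+g)=m(x)^2R^g.$$

Hence $H_q$ contains $L^g$ and $R^g$.

**Lemma 8.** Let $w$ be a nonempty word over $\mathcal A$, let $a,b,c,d$ be the entries of $M_w$, and put $h=\gcd(c,g)$. Every integer $\equiv a\pmod{gh}$ is an admissible denominator. If $w$ has even length, every integer $\equiv a+d\pmod{gh}$ is an admissible trace.

*Proof.* For all integers $u,v$, the matrix $L^{gu}M_wR^{gv}$ is congruent modulo $q$ to the matrix of a word over $\mathcal A$ whose length has the parity of $w$. Its lower right entry is $d$, and its upper left entry is

$$a+g(uc+vb+guvd).$$

By the Chinese remainder theorem, it suffices to solve $uc+vb+guvd=z$ in $\mathbb Z_p$ for every prime $p$ and every $z\in h\mathbb Z$. Write $\nu$ for the $p$-adic valuation.

- If $\nu(c)\le\nu(g)$, take $v=0$ and $u=z/c$.
- If $\nu(c)>\nu(g)\ge\nu(b)$, take $u=0$ and $v=z/b$.
- If $\nu(b),\nu(c)>\nu(g)$, then $p\nmid d$ and $\nu(c+gd)=\nu(g)$. Take $v=1$ and $u=(z-b)/(c+gd)$. ∎

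One may append a power of $m(x+g)$ that is trivial modulo $q$. So nothing changes if finite continued fractions are required to end in a letter greater than 1.

**Lemma 9.** We have $\delta_{\mathcal A}>1/2$ if either of the following holds:

1. $\sum_{x\in\mathcal A}\frac1{x+1}>1$;
2. $1\in\mathcal A$ and $\sum_{x\in\mathcal A\setminus\{1\}}\frac1{x+3/2}>\frac13$.

*Proof.* Let $(a_w,b_w)$ be the top row of $M_w$. By the standard pressure formula (see [JP]), $\delta_{\mathcal A}$ is the unique zero of the strictly decreasing function

$$P(\sigma)=\lim_{n\to\infty}\frac1n\log\sum_{w\in\mathcal A^n}a_w^{-2\sigma}.$$

Suppose that $\beta\ge0$ and $\lambda>1$ satisfy

$$\sum_{x\in\mathcal A}\frac{1+\beta y}{x+\beta+y}\ge\lambda\qquad(0\le y\le1).\tag{4}$$

Appending $x$ replaces the top row $(a,b)$ by $(xa+b,a)$. Taking $y=b/a\in[0,1]$ in (4) gives

$$\sum_{x\in\mathcal A}\frac1{xa+b+\beta a}\ge\frac{\lambda}{a+\beta b}.$$

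By induction,

$$\sum_{w\in\mathcal A^n}a_w^{-1}\ge\sum_{w\in\mathcal A^n}(a_w+\beta b_w)^{-1}\ge\lambda^n.$$

Thus $P(1/2)>0$, and so $\delta_{\mathcal A}>1/2$.

Under condition 1, (4) holds with $\beta=0$. Under condition 2 it holds with $\beta=1/2$, because

$$\frac1{1+y/2}-\frac1{3/2+y}=\frac{2(1+y)}{6+7y+2y^2}\le\frac13 .\qquad∎$$

## 5. The counterexamples

### Proof of Theorem 1

*Obstruction.* Suppose $M_w\in\Gamma_{\mathcal A}$ has trace $t\in\mathcal E$. Then $t\equiv7\pmod 8$. By Proposition 6, the length of $w$ is $4$ or $8$ modulo 12. Therefore $c$ is odd and $\left(\frac dc\right)=-1$. But Proposition 7 gives $\left(\frac dc\right)=1$, a contradiction.

*Admissibility.* Choose $x,x+g\in\mathcal A$ with $g>0$, so that $8\mid g$.

If $g=8$, apply Lemma 8 to $m(x)^4$, whose entry $c$ is odd. Every integer $\equiv7\pmod 8$ is then admissible, and this includes all of $\mathcal E$.

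In general, put $\tau_j=\operatorname{tr}m(x)^{2^j}$ for $j\ge1$. Then

$$\tau_1=x^2+2,\qquad \tau_{j+1}=\tau_j^2-2,$$

so every $\tau_j$ is $\equiv3\pmod4$. If a prime $p$ divides $\tau_j$, all later terms are $\equiv\pm2\pmod p$. Hence the $\tau_j$ are pairwise coprime, and we can fix $j$ with $\gcd(\tau_j,g)=1$.

By Dirichlet's theorem there are infinitely many primes $s\equiv-\tau_j\pmod{g^2}$. Each is $\equiv1\pmod4$, so $s^2-2\in\mathcal E$. Also $s^2-2\equiv\tau_{j+1}\pmod{g^2}$, so $s^2-2$ is admissible by Lemma 8.

*Dimension.* For $\{1,9,\dots,97\}$, Lemma 9 applies because

$$\sum_{k=1}^{12}\frac1{8k+5/2}=0.3382\ldots>\frac13.\qquad∎$$

### Proof of Theorem 2

Let $r$ be a letter of $\mathcal A$, and define $f_n$ as in the proof of Proposition 6. Modulo 3, the sequence $f_0,f_1,\dots$ has period 8 and begins

$$0,\ 1,\ r,\ 2,\ 0,\ 2,\ -r,\ 1 .$$

Thus $3\mid f_n$ exactly when $4\mid n$. By Proposition 6, $8\mid f_n$ exactly when $6\mid n$.

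*Obstruction.* Suppose a word over $\mathcal A$ has denominator $16s^2$ with $3\nmid s$. Prefix the letter $r$, and let $n$ be the length of the new word $w$. Prefixing moves the top row to the bottom. So $M_w$ has bottom row $(c,d)$ with

$$c=16s^2\equiv f_n\pmod{24}.$$

Hence $6\mid n$ and $4\nmid n$, that is, $n\equiv6\pmod{12}$. Proposition 6 gives $\left(\frac cd\right)=-1$. This is impossible because $c$ is a square.

*Admissibility.* Both $f_6$ and $f_{18}$ are divisible by 8, and they have opposite nonzero residues modulo 3. So one of $m(r)^5$ and $m(r)^{17}$ has upper left entry $\equiv16\pmod{24}$. Its lower left entry, $f_5$ or $f_{17}$, is prime to 24. By Lemma 8, every integer $\equiv16\pmod{24}$ is admissible. This includes $16s^2$ whenever $3\nmid s$.

*Dimension.* For $\{1,25,\dots,79993\}$, Lemma 9 applies because $e^8<2981$ and

$$\sum_{k=1}^{3333}\frac1{24k+5/2}\ge\frac1{24}\log\frac{80018.5}{26.5}>\frac{\log 3000}{24}>\frac13.\qquad∎$$

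### Proof of Theorem 3

We have $2312=8\cdot17^2$, $8\mid1232$ and $1232^2+4=17^2\cdot5252$. So $t=s^2+2$ satisfies

$$t\equiv2\pmod{64},\qquad t\equiv-2\pmod{17^2}.$$

*Admissibility.* Let $x\in\mathcal A$. Then $x$ is even and $17\mid x^2+2$. Hence $\operatorname{tr}m(x)^4=(x^2+2)^2-2$ is $\equiv2\pmod{16}$ and $\equiv-2\pmod{17^2}$. It is therefore congruent to $t$ modulo $68^2$, and Lemma 8 shows that $t$ is admissible.

*Obstruction.* Suppose a word $w$ of length $2k$ over $\mathcal A$ has trace $t$. The matrix $m(10)^2$ has determinant 1 and trace $102\equiv0\pmod{17}$, so its square is $-I$ modulo 17. Thus $t\equiv-2\pmod{17}$ forces $k\equiv2\pmod4$.

Appending two letters $x,y\equiv2\pmod4$ changes the bottom row by

$$d'=d+xc,\qquad c'=c+yd'.$$

We start from $(c,d)=(0,1)$, so $c$ stays even and $d$ stays odd. By (2), and trivially when $c=0$,

$$\left(\frac{2c'}{d'}\right)=\left(\frac{2c}{d'}\right)=\left(\frac{2c}{d}\right).$$

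Hence $\left(\frac{2c}d\right)=1$ for $M_w$.

The same recursion shows that $(c \bmod 4,\ d \bmod 8)$ equals

$$(0,1),\quad(2,1),\quad(0,5),\quad(2,5)$$

for $k\equiv0,1,2,3\pmod4$ respectively. In our case $4\mid c$ and $d\equiv5\pmod8$. Reversing $w$ transposes $M_w$, so $4\mid b$ as well.

By (3), $bc=d(t-2)-(d-1)^2$, which has 2-adic valuation exactly 4. Thus $c=4c_0$ with $c_0$ odd. Since $t-2$ is a square, Proposition 7 gives $\left(\frac d{c_0}\right)=1$. Therefore

$$\left(\frac{2c}{d}\right)=\left(\frac2d\right)^3\left(\frac{c_0}d\right)=-\left(\frac d{c_0}\right)=-1,$$

a contradiction.

*Dimension.* By the first condition of Lemma 9, the alphabet $\{10,78,\dots,10+68N\}$ has dimension greater than $1/2$ for all large $N$. ∎

## 6. Proof of Theorem 4

Let $\{1,9\}\subset\mathcal A\subset1+8\mathbb Z$. Take $q=8$ in the definition of compatibility. By Proposition 6, a compatible matrix with trace $\equiv7\pmod8$ has $c$ odd and $J=-1$. By Proposition 7, its trace is not in $\mathcal E$. It remains to prove the converse.

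### Step 1. A criterion for compatibility

We claim that a matrix $M\in\mathrm{SL}_2(\mathbb Z)$ with positive entries is compatible if, for some even $n$,

$$M\equiv m(1)^n\pmod8\quad\text{and}\quad J(M)=J(m(1)^n).\tag{5}$$

It suffices to consider moduli $q$ divisible by 8. We first show that $H_q$ contains every element of $\mathrm{SL}_2(\mathbb Z/q)$ that is $\equiv I\pmod8$.

The group $H_q$ contains $L^{8u}$, $R^{8u}$ and $N_u=m(1)^4L^{8u}m(1)^{-4}$ for all $u$. We can choose $u$ to vanish modulo all but one of the prime-power factors of $q$, so these factors may be treated separately.

Modulo an odd prime power, $L^8$ and $R^8$ generate $\mathrm{SL}_2$. Modulo a power of 2, a matrix $\equiv I\pmod 8$ factors as

$$\begin{pmatrix}a&b\\c&d\end{pmatrix}=R^{c/a}\operatorname{diag}(a,a^{-1})\,L^{b/a}.$$

The upper left entry of $N_u$ is $1-120u$, which takes every value $\equiv1\pmod 8$. Factoring $N_u$ therefore supplies all the diagonal matrices needed.

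Now assume (5). By what we have shown, some $M_w\in\Gamma_{\mathcal A}$ is congruent to $M$ modulo $q$. The six even columns of the table in Proposition 6 have distinct pairs $(c,d)$, so $w$ has length $\equiv n\pmod{12}$. Hence $J(M_w)=J(M)$, which proves the claim.

### Step 2. Traces other than 7 modulo 8

A matrix in $\Gamma_{\mathcal A}$ with even trace $t$ is $\equiv eI\pmod 8$, where $e\in\{1,5\}$. Then $\det(M-eI)=1-et+e^2$ is divisible by 64. So every admissible $t$ satisfies

$$t\equiv3,7\pmod 8\qquad\text{or}\qquad t\equiv2,18\pmod{64}.$$

For large $t\equiv3\pmod8$, $t\equiv2\pmod{64}$ and $t\equiv18\pmod{64}$ respectively, the matrices

$$\begin{pmatrix}t-1&t-2\\1&1\end{pmatrix},\qquad\begin{pmatrix}t-1&\frac{t-2}8\\8&1\end{pmatrix},\qquad\begin{pmatrix}t-5&\frac{5t-26}8\\8&5\end{pmatrix}$$

satisfy (5) with $n=2$, $12$ and $6$.

### Step 3. Reduction for traces 7 modulo 8

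Let $t\equiv7\pmod 8$. It suffices to find integers $c,d$ with

$$0<c\le t/8,\qquad c\equiv\pm3 \pmod 8,\qquad d^2-td+1\equiv0\pmod c,\qquad \left(\frac dc\right)=-1.\tag{6}$$

Indeed, adjust $d$ modulo $c$ so that $0<d<8c$ and $(c,d)\equiv(3,2)$ or $(5,5)\pmod8$. Put $a=t-d$ and $b=(ad-1)/c$. The resulting matrix has positive entries, trace $t$ and $J=-1$. It is congruent modulo 8 to $m(1)^4$ or $m(1)^8$, so it satisfies (5).

### Step 4. The genus character $L$-function

Put $\Delta=t^2-4$, and define real Dirichlet characters

$$\chi_\pm(n)=\left(\frac n{t\pm2}\right),\qquad\chi=\chi_+\chi_-.$$

Let $\psi$ be the character modulo 8 with $\psi(n)=\left(\frac2n\right)$ for odd $n$. Since $t\pm2\equiv1\pmod4$, we have $\chi_\pm(n)=\left(\frac{t\pm2}n\right)$ for odd $n>0$.

The characters $\chi$ and $\chi_-$ are nonprincipal, because $\Delta$ and $t-2\equiv5\pmod 8$ are not squares. The product of $\psi$ with any character of odd modulus is also nonprincipal.

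For $n$ prime to $2\Delta$, the congruence $d^2-td+1\equiv0\pmod n$ has

$$\rho(n)=\prod_{p\mid n}(1+\chi(p))$$

solutions. Each solution satisfies $d(t+2)\equiv(d+1)^2 \pmod n$, so $\left(\frac dn\right)=\chi_+(n)$.

For $\eta\in\{1,\psi,\chi_+,\psi\chi_+\}$ and $\operatorname{Re}z>1$, we have

$$\sum_{(n,2\Delta)=1}\frac{\rho(n)\eta(n)}{n^z}=\frac{L_*(z,\eta)L_*(z,\eta\chi)}{\zeta_*(2z)},\tag{7}$$

where the star removes the Euler factors at primes dividing $2\Delta$. Indeed, at any other prime $p$, both sides have local factor $(1+\eta(p)p^{-z})/(1-\eta(p)p^{-z})$ if $\chi(p)=1$, and local factor 1 if $\chi(p)=-1$. For $\eta=\chi_+$ the numerator is $L_*(z,\chi_+)L_*(z,\chi_-)$. This is the genus character factorization away from $2\Delta$.

We use two standard estimates for a nonprincipal real character $\xi$ modulo $q$; see [IK, Chapters 5 and 12].

- **Burgess:** $L(z,\xi)\ll_\varepsilon |z|\,q^{3/16+\varepsilon}$ for $1/2\le\operatorname{Re}z\le1$.
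- **Siegel:** $L(1,\xi)\gg_\varepsilon q^{-\varepsilon}$, with an ineffective constant.

Fix a nonzero smooth function $W\ge0$ supported in $[1/2,1]$. For $1\le X\le t$, put

$$S(\eta)=\sum_{(n,2\Delta)=1}\rho(n)\eta(n)W(n/X).$$

Apply Mellin inversion to (7) and move the contour to $\operatorname{Re}z=1/2+\varepsilon$. On this line $\zeta(z)\ll|z|$, while the removed Euler factors and $1/\zeta_*(2z)$ contribute $O_\varepsilon(t^\varepsilon)$. A pole is crossed only for $\eta=1$. After renaming $\varepsilon$, we obtain

$$S(\eta)=\mathbf 1_{\eta=1}\,C_tX+O_\varepsilon\big(X^{1/2}Q^{3/16}t^\varepsilon\big),\tag{8}$$

where

$$C_t=\frac{\varphi(2\Delta)}{2\Delta}\,\frac{L_*(1,\chi)}{\zeta_*(2)}\int W(y)\,dy\ \gg_\varepsilon\ t^{-\varepsilon}.$$

Here $Q$ bounds the product of the conductors of $\eta$ and $\eta\chi$. We may always take $Q=64t^2$. If $t+2$ is a square and $\eta\in\{1,\psi\}$, we may take $Q=64t$.

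### Step 5. Conclusion

Let $t\equiv7\pmod8$ be large, with $t\notin\mathcal E$. There are two cases.

**Case 1: $t+2$ is not a square.** Then $\chi_+$ is nonprincipal. Take $X=t/8$. By (8),

$$\sum_{(n,2\Delta)=1}\rho(n)\big(1-\psi(n)\big)\big(1-\chi_+(n)\big)W(n/X)=C_tX+O_\varepsilon(t^{7/8+\varepsilon})>0.$$

So some $n\le t/8$ has $\rho(n)>0$ and $\psi(n)=\chi_+(n)=-1$. Then $c=n$, with any root $d$, satisfies (6).

**Case 2: $t+2=s^2$, and a prime $\ell\equiv3\pmod4$ divides $s$.** Here $\chi_+$ is principal, so the assertion about poles and formula (8) are made only for $\eta\in\{1,\psi\}$. Take $X=t/(8\ell)$, which is $\gg t^{1/2}$. Then

$$\sum_{(n,2\Delta)=1}\rho(n)\big(1-\psi(\ell n)\big)W(n/X)=C_tX+O_\varepsilon(X^{1/2}t^{3/16+\varepsilon})>0,$$

because $X^{1/2}\gg t^{1/4}$.

Choose an $n$ that contributes, and put $c=\ell n$. Choose $d$ to be a root modulo $n$ with $d\equiv-1\pmod\ell$. It is also a root modulo $\ell$, since $\ell\mid t+2$. The conductor prime $\ell$ now supplies the required sign:

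$$\left(\frac dc\right)=\left(\frac{-1}\ell\right)\chi_+(n)=-1.$$

So (6) holds in this case too. ∎

Theorem 4 suggests a corrected conjecture, which we do not prove: if $\{1,9\}\subset\mathcal A\subset1+8\mathbb Z$ and $\delta_{\mathcal A}>1/2$, then every sufficiently large admissible trace outside $\mathcal E$ lies in $\mathcal T_{\mathcal A}$.
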